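\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\jc}{\llbracket\bar\chi\rrbracket}
\newcommand{\Ex}{\mathcal E}
\newcommand{\Ds}{\mathcal D}
\newcommand{\TJ}{\mathcal T}
\newcommand{\ZZ}{\mathcal Z}

\title{Weak--Strong Uniqueness and Global Weak Solutions for Anisotropic Multi-phase Mullins--Sekerka Flow with Triple Junctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

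\begin{document}
\maketitle

\begin{abstract}
A weak--strong uniqueness principle is proved for the multi-phase Mullins--Sekerka flow in $\R^2$, with triple junctions and a different anisotropy for each pair of phases. Under a pointwise condition that excludes wetting and nucleation, every varifold solution satisfying the sharp energy inequality coincides with the classical solution for as long as the latter exists, and a stability estimate holds. The varifolds are not assumed to be integral or rectifiable. The proof combines a first-order relative energy estimate with a dual linear problem on the curve network. Weak solutions of the same class are constructed for all times, without an energy convergence hypothesis, as limits of an area-preserving polygonal scheme that allows topological changes.
\end{abstract}

\section{Introduction}

In the multi-phase Mullins--Sekerka flow, a network of curves is moved by the flux of harmonic potentials whose differences on each curve equal its anisotropic curvature. The area of every phase is conserved and the interfacial energy decreases. Classical solutions have a limited life span, because drops disappear and curves collide or shrink to points. Front-tracking methods share this limitation. In particular, the structure-preserving boundary element computations of Eto \cite{E26} end before the first topological change, and that paper lists this among its restrictions.

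To go further, one needs a notion of weak solution with two properties. Solutions should exist for all times, and they should agree with the classical solution while it exists. The second property is delicate, since the flow has no comparison principle and a weak solution may carry interfaces that are invisible in the phases.

The two-phase model goes back to \cite{MS63} and the multi-phase model to Bronsard, Garcke and Stoth \cite{BGS98}. Earlier results fall into three groups. \textit{Classical solutions} are known to exist locally in time for two phases \cite{ES97}, and are the reference objects of the schemes for networks in \cite{EGN24,E26}. \textit{Weak solutions} were obtained by implicit time discretization in \cite{LS95} for two phases and in \cite{BGS98} for several, in both cases assuming that no energy is lost in the limit. For two isotropic phases, unconditional varifold solutions are due to Chen \cite{Chen96}, R\"oger \cite{R05}, and Hensel and Stinson \cite{HS24}, the last with a sharp dissipation inequality. \textit{Relative energy methods} give weak--strong uniqueness for two-phase fluids \cite{FH20} and for multi-phase and anisotropic mean curvature flow \cite{FHLS20,HL21,LSU22}. The result closest to ours is that of Fischer, Hensel, Laux and Simon \cite{FHLS24}, who prove it for the isotropic two-phase Mullins--Sekerka flow in dimensions two and three. To our knowledge, no such result was available with triple junctions or with anisotropy.

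The proof in \cite{FHLS24} requires integer-rectifiable varifolds. It shows that the weak interface is a regular graph at times of moderate dissipation, and then compares Dirichlet-to-Neumann operators. This route is hard to follow for anisotropic networks. There is no monotonicity formula, the junctions move, and limits of approximate solutions may be averages of varifolds.

We use no regularity of the weak solution. The energy inequality bounds the relative energy and the relative dissipation by the \emph{first} power of the displacement between the two solutions. Conversely, the displacement solves the linearized flow up to errors of the size of these two quantities. Testing with a solution of the dual problem, as in Holmgren's method, bounds the displacement by a small multiple of itself on a short time interval. Our error functionals are modeled on those of \cite{FH20,FHLS20,FHLS24,LSU22}, the calibrations on \cite{LM94,FHLS20}, and the oriented varifolds on \cite{HL21,HS24}.

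We obtain the following results.
\begin{itemize}
\item Weak--strong uniqueness and stability for any number of phases, with triple junctions and pair-dependent anisotropies, among general varifold solutions (Theorem~\ref{thm:main}). The hypothesis on the anisotropies holds for all those used in the experiments of \cite{E26} (Proposition~\ref{prop:suff}).
\item Uniqueness across singular times of piecewise classical solutions, such as the extinction of a drop (Corollary~\ref{cor:piece}).
\item Unconditional global existence in the same class, by convergence of a boundary-only polygonal scheme through topological changes. The whole sequence converges to the classical solution when Theorem~\ref{thm:main} applies (Theorem~\ref{thm:scheme}).
\end{itemize}

Sections~\ref{sec:setting} and~\ref{sec:weak} define classical and weak solutions. Section~\ref{sec:rel} contains the relative energy estimate, and Section~\ref{sec:lin} linearizes the Gibbs--Thomson law for varifolds. The dual problem and the main theorem occupy Section~\ref{sec:dual}. Section~\ref{sec:scheme} treats the scheme, and Section~\ref{sec:conclusion} records what remains open.

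\section{Problem setting}\label{sec:setting}

There are $I_P\ge2$ phases, numbered $0,\dots,I_P-1$. We write $(a_1,a_2)^\perp=(-a_2,a_1)$. For $p\ne q$, let $\gamma_{pq}=\gamma_{qp}$ be a norm on $\R^2$, smooth away from the origin, with $\nu^\perp\cdot D^2\gamma_{pq}(\nu)\nu^\perp>0$ for $|\nu|=1$. Its dual norm is $\gamma_{pq}^\circ$. This includes the square-root class of \cite{E26}.

A \emph{partition} is a vector $\chi=(\chi_p)$ of characteristic functions with sum $1$, whose phases $p\ge1$ have finite perimeter and finite positive area. Its energy $E(\chi)$ is the sum over $p<q$ of the integrals of $\gamma_{pq}(\nu)$ over the common reduced boundary of the phases $p$ and $q$.

A \emph{regular network} $\Gamma$ is a finite union of compact embedded $C^2$ curves $\Gamma_i$. They are disjoint, except that their end points meet in triples at junctions $\TJ_k$, where all three angles lie in $(0,\pi)$. The network is the interface of a partition $\bar\chi$ whose unbounded region has phase $0$, and $\Gamma_i$ separates two different phases $p_i^-$ and $p_i^+$.

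On $\Gamma_i$, let $s$ be the arc length, $'=\partial_s$, and $\tau$ the unit tangent. The normal $n=-\tau^\perp$ points into $p_i^+$. With $\gamma_i=\gamma_{p_i^-p_i^+}$, define
\[
 n'=-\varkappa\tau,\qquad a=\tau\cdot D^2\gamma_i(n)\tau,\qquad \kappa_\gamma=a\varkappa,\qquad [f]=f\cdot\jc=f_{p_i^+}-f_{p_i^-}
\]
for any family $f=(f_p)$. At a junction, $\varepsilon_i=1$ if $\Gamma_i$ ends there and $\varepsilon_i=-1$ if it starts there. Three quantities attached to the three curves have the form $[f]_i$ exactly when their sum with the signs $\varepsilon_i$ vanishes.

A function $\beta$ on $\Gamma$ has \emph{zero flux} if $\int_\Gamma\beta\jc=0$. Its single-layer potential is
\[
 S\beta(x)=\int_\Gamma G(x-x')\,\beta(x')\jc(x')\dd s(x'),\qquad G(x)=-\tfrac1{2\pi}\log|x|.
\]
It vanishes at infinity, and $\int\nabla S\beta:\nabla\phi=\int_\Gamma\beta[\phi]$ whenever $\nabla\phi\in L^2(\R^2)$.

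\begin{definition}[Classical solution]\label{def:classical}
Let regular networks $\Gamma(t)$, $0\le t\le T$, be parametrized by maps $X_i(t,u)$, with $u$ in $[0,1]$ or in the circle and $\partial_uX_i\ne0$. Assume that $X_i,\partial_tX_i\in C([0,T];C^2)$ and that $\partial_t^2X_i$ is continuous. They form a \emph{classical solution} if $V=\partial_tX\cdot n$ has zero flux and there is $\bar c(t)\in\R^{I_P}$ with zero sum such that
\begin{equation}\label{eq:strong}
 \bar w=SV+\bar c,\qquad [\bar w]=\kappa_\gamma\ \text{ on }\Gamma(t),\qquad \sum_i\varepsilon_iD\gamma_i(n_i)=0\ \text{ at each junction}.
\end{equation}
\end{definition}

This is the system of \cite[Section~2]{E26}, with the bulk equations expressed through $S$. The gradient of $\bar w$ may be unbounded at the junctions. A classical solution satisfies $\partial_t\bar\chi=\Delta\bar w$ and $\frac{\mathrm d}{\mathrm dt}E(\bar\chi)=-\|\nabla\bar w\|_{L^2}^2$; see \cite[Section~3]{E26}.

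Uniqueness cannot be expected if inserting a new phase lowers the energy. We exclude this by a pointwise form of the paired calibrations of \cite{LM94}.

\begin{definition}\label{def:cal}
A classical solution is \emph{strictly calibrated} if the following holds at all times.
\begin{itemize}
\item[(a)] At each point of each $\Gamma_i$, end points included, there are $\xi_0,\dots,\xi_{I_P-1}\in\R^2$ with $[\xi]_i=D\gamma_i(n_i)$ and $\gamma_{pq}^\circ(\xi_q-\xi_p)<1$ for all other pairs of phases.
\item[(b)] At each junction there are such vectors with $[\xi]_i=D\gamma_i(n_i)$ for all three curves and the strict inequality for all other pairs.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:suff}
Every classical solution is strictly calibrated in each of the following cases:
\begin{itemize}
\item[(i)] $I_P=2$;
\item[(ii)] $I_P=3$, and $\gamma_{pq}<\gamma_{pr}+\gamma_{rq}$ on $\mathbb S^1$ for distinct $p,q,r$;
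\item[(iii)] $I_P$ is arbitrary, and $\gamma_{pq}<\frac32\gamma_{p'q'}$ on $\mathbb S^1$ for any two pairs.
\end{itemize}
\end{proposition}
\begin{proof}
Case (i) is trivial. In case (ii), (b) is the junction condition in \eqref{eq:strong}. Property (a) holds because the unit ball of $\gamma^\circ_{pq}$ lies in the sum of the open unit balls of $\gamma_{pr}^\circ$ and $\gamma_{rq}^\circ$. In case (iii), choose the vectors of the two or three phases present with the required differences and with sum zero, and let all others vanish. Each difference has every dual norm below $\frac32$, and each vector is half a difference or a third of a sum of two differences.
\end{proof}

The anisotropies in \cite[Section~7]{E26} differ by a factor of at most $1.3$, so (iii) covers them.

\section{Weak formulation}\label{sec:weak}

An \emph{interface measure} for a partition $\chi$ is a family $\mu=(\mu_{pq})_{p\ne q}$ of finite non-negative measures on $\R^2\times\mathbb S^1$ such that $\mu_{qp}$ is the image of $\mu_{pq}$ under $\nu\mapsto-\nu$ and
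\[
 D\chi_q=\sum_{p\ne q}\int_{\mathbb S^1}\nu\dd\mu_{pq}(\cdot,\nu).
\]
The \emph{canonical} one is arc length on the reduced boundaries, with $\nu$ pointing from $p$ to $q$. We write $\int F\dd\mu=\sum_{p<q}\int F_{pq}\dd\mu_{pq}$ and $\mu_q=\sum_p\mu_{pq}$, so that $|D\chi_q|\le\mu_q$. For continuous, compactly supported $W^{1,1}$ vector fields $\eta_p$,
\begin{equation}\label{eq:compat}
 \int(\eta_q-\eta_p)\cdot\nu\dd\mu=-\int\chi\cdot\dv\eta .
\end{equation}
The energy and first variation of $\mu$ are
\[
 E(\mu)=\int\gamma_{pq}(\nu)\dd\mu,\qquad \delta\mu(\zeta)=\int D\gamma_{pq}(\nu)^\perp\cdot\nabla\zeta\,\nu^\perp\dd\mu .
\]

\begin{definition}[Weak solution]\label{def:weak}
A \emph{weak solution} on $[0,T]$ with initial partition $\chi^0$ consists of partitions $\chi(t)$, a measurable family of interface measures $\mu_t$ for them (for a.e.\ $t$), and $w\in L^2(0,T;H^1_{\rm loc}(\R^2))^{I_P}$ with $\sum_pw_p=0$. We require that $\chi-\chi^0\in C([0,T];L^1)$, that $\chi(0)=\chi^0$, that $\partial_t\chi=\Delta w$ in distributions, and that for a.e.\ $t$
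\begin{align}
 \delta\mu_t(\zeta)&=\sum_p\int\chi_p\dv(w_p\zeta)\qquad\text{for all }\zeta\in C^1_c(\R^2;\R^2),\label{eq:GT}\\
 E(\mu_t)&+\int_0^t\|\nabla w\|_{L^2}^2\le E(\chi^0).\label{eq:EI}
\end{align}
\end{definition}

A classical solution with its canonical measure $\bar\mu$ is a weak solution. By logarithmic cut-off functions, every bounded $\phi$ with $\nabla\phi\in L^2$ is an admissible test function:
\begin{equation}\label{eq:diff}
 \int(\chi(t_2)-\chi(t_1))\cdot\phi=-\int_{t_1}^{t_2}\!\!\int\nabla w:\nabla\phi .
\end{equation}
In particular, the areas of the phases are conserved.

\begin{lemma}\label{lem:mult}
Let $\mathcal K$ be an $L^1$-compact set of partitions. For each $\chi$ in an $L^1$-neighborhood of $\mathcal K$ there are fields $\zeta^j$, bounded in $C^2$ and supported in a fixed disc, with $\int\chi_p\dv\zeta^j=\delta_{pj}$ for $p,j\ge1$. If \eqref{eq:GT} holds for these fields and $\sum_pw_p=0$, then $\|w\|_{H^1(\Omega)}\le C_\Omega(E(\mu)+\|\nabla w\|_{L^2})$ for every disc $\Omega$.
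\end{lemma}
\begin{proof}
The functionals $\zeta\mapsto\int\chi_p\dv\zeta$, $p\ge1$, are linearly independent, because no nontrivial combination of these $\chi_p$ is constant. This gives the fields for one partition, and continuity and compactness give the uniform statement. Testing \eqref{eq:GT} with $\zeta^j$ bounds the mean of $w_j-w_0$ on a large disc. The Poincar\'e inequality does the rest.
\end{proof}

\section{Relative energy}\label{sec:rel}

In Sections~\ref{sec:rel}--\ref{sec:dual} we fix a strictly calibrated classical solution on $[0,T]$ and a weak solution with the same phase areas. Constants $c,C$, and those implied by $\lesssim$ and $O(\cdot)$, depend only on the classical solution and the anisotropies. So does the small length $r_0$. The disc $\Omega$ contains the $2$-neighborhood of every $\Gamma(t)$.

Let $\Gamma_{pq}$ be the union of the curves between the phases $p$ and $q$. Let $d$, $d_{pq}$ and $r$ be the distances to $\Gamma$, to $\Gamma_{pq}$ and to the set of junctions, with the value $\infty$ for an empty set. Put $\Lambda=1+\log^+(1/r)$ and
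\[
 \rho=\chi-\bar\chi,\qquad v=w-\bar w,\qquad \Ds=\|\nabla v\|_{L^2},\qquad b^2=\int\min(1,d)\,|\rho| .
\]
Then $\int\rho=0$, and $b$ is bounded and continuous in time. Near $\Gamma_i$ we use the coordinates $x=X_i(s)+yn_i(s)$. Their Jacobian is $J=1-\varkappa y$, and $\dv(F\tau)=J^{-1}\partial_sF$.

Since the angles are less than $\pi$, a nearest point $\pi(x)\in\Gamma$ of a point $x\notin\Gamma$ is never a junction. On each normal segment, $(\int|\rho|\dd y)^2\lesssim\int|y||\rho|\dd y$. The Cauchy--Schwarz inequality therefore gives
\begin{equation}\label{eq:slice}
 \int_{\{d<r_0\}}|\rho|\,|F\circ\pi|\lesssim b\,\|F\|_{L^2(\Gamma)},\qquad\text{and hence}\qquad \int|\rho|\Lambda\lesssim b .
\end{equation}

For densities $f_i(u)$ with $\sum_i\jc_i\int f_i\dd u=0$, write
\[
 \mathcal S_tf=\sum_i\jc_i\int G(\cdot-X_i(t,u))f_i(u)\dd u,
\]
so that $S\beta=\mathcal S_t(\beta|\partial_uX|)$ at time $t$. We have $|\mathcal S_tf|\lesssim\|f\|_\infty$. The classical bound for Cauchy integrals on arcs \cite{Mu53} says that $\int\nabla G(x-X_i)f_i\dd u=O(\|f\|_{C^1}\Lambda(x))$ off $\Gamma$. Thus $|\nabla\bar w|\lesssim\Lambda$. By \eqref{eq:strong}, $\kappa_\gamma$ and $\varkappa$ are then bounded in $W^{1,100}(\Gamma_i)$.

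If $f(t)$ is bounded in $C^1$ and Lipschitz in time with values in $L^\infty$, then $\phi(t)=\mathcal S_tf(t)$ satisfies
\begin{equation}\label{eq:chain}
 \partial_t\phi=\mathcal S_t\partial_tf+O(\|f\|_{C^1}\Lambda),\qquad
 \frac{\mathrm d}{\mathrm dt}\int\rho\cdot\phi=\int\rho\cdot\partial_t\phi-\int\nabla v:\nabla\phi ,
\end{equation}
and $\int\rho\cdot\phi$ is absolutely continuous. The second formula follows from \eqref{eq:diff} by summing over fine subdivisions in time. Indeed, $\rho$ is bounded and continuous in $L^1$, and $\nabla\phi$ is weakly continuous in $L^2$.

Let $n_{pq}(x)$ be the normal from $p$ to $q$ at a point of $\Gamma_{pq}$ nearest to $x$, or any unit vector if $\Gamma_{pq}$ is empty.

\begin{lemma}\label{lem:cal}
At each time there are uniformly Lipschitz fields $\xi_p$, supported in $\Omega$, such that $[\xi]=D\gamma_i(n)$ on $\Gamma_i$ and
\begin{equation}\label{eq:coerc}
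 e_{pq}(x,\nu):=\gamma_{pq}(\nu)-(\xi_q-\xi_p)(x)\cdot\nu\gtrsim|\nu-n_{pq}(x)|^2+\min(1,d_{pq}(x)).
\end{equation}
\end{lemma}
\begin{proof}
Definition~\ref{def:cal}(a) and a partition of unity give a Lipschitz family $\xi^\flat(s)$ along $\Gamma_i$ with $[\xi^\flat]_i=D\gamma_i(n)$ and all other dual norms at most $1-c$. Near an end point $s=0$, take the vectors from (b) and adjust $\xi_{p_i^+}$ by $O(s)$ to keep the same identity. Call the result $\xi^\sharp(s)$. With $K$ large, use $(1-Ks)\xi^\sharp+Ks\xi^\flat$ for $s\le1/K$ and $\xi^\flat$ elsewhere. By convexity, this Lipschitz field on $\Gamma$ satisfies
\[
 \gamma^\circ_{pq}(\xi_q-\xi_p)\le1-c\min(1,d_{pq}).
\]
Extend it as a Lipschitz field and multiply by $(1-K'd)_+$ with $K'$ large. The inequality then holds on $\R^2$ with a smaller $c$, so $e_{pq}\gtrsim\min(1,d_{pq})$. Moreover, $\xi_q-\xi_p=D\gamma_{pq}(n_{pq})+O(d_{pq})$ and $\gamma_{pq}(\nu)-D\gamma_{pq}(n)\cdot\nu\gtrsim|\nu-n|^2$. This proves \eqref{eq:coerc}. The constants are uniform by compactness of $[0,T]$.
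\end{proof}

The \emph{relative energy} is $\Ex=\int e\dd\mu$. Applying \eqref{eq:compat} to $\psi\xi$, with $0\le\psi\le1$ Lipschitz, gives
\begin{equation}\label{eq:mass}
 \int\psi\dd\mu\lesssim\Ex+\int_\Gamma\psi+\int|\rho|\,(|\nabla\psi|+\psi).
\end{equation}
In particular, a disc of radius $\varrho\le1$ has $\mu$-measure $O(\Ex+\varrho)$.

\begin{proposition}\label{prop:rel}
Let $\Theta(t)=E(\chi^0)-\int_0^t\|\nabla w\|_{L^2}^2-E(\bar\chi(t))$. Then $\Ex(t)\le\Theta(t)+C\|\rho(t)\|_{L^1}$ for a.e.\ $t$, and for all $t$
\begin{equation}\label{eq:rel}
 \Theta(t)+\int_0^t\Ds^2\le\Theta(0)+C\Bigl(b(0)+\|\rho(t)\|_{L^1}+\int_0^tb\Bigr).
\end{equation}
\end{proposition}
\begin{proof}
By \eqref{eq:compat} for $\mu$ and for $\bar\mu$, we have $\Ex=E(\mu)-E(\bar\chi)+\int\rho\cdot\dv\xi$. The first claim now follows from \eqref{eq:EI}. Next, $\|\nabla w\|^2-\|\nabla\bar w\|^2=\Ds^2+2\int\nabla v:\nabla SV$. Hence \eqref{eq:chain} with $\phi=SV$ gives
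\[
 \Theta(t)+\int_0^t\Ds^2=\Theta(0)+2\Bigl[\int\rho\cdot SV\Bigr]_0^t-2\int_0^t\!\!\int\rho\cdot\partial_t(SV).
\]
Since $|SV|\lesssim1$ and $|\partial_t(SV)|\lesssim\Lambda$, \eqref{eq:slice} yields \eqref{eq:rel}.
\end{proof}

\section{Linearized Gibbs--Thomson law}\label{sec:lin}

In this section the time is fixed, \eqref{eq:GT} holds, and
\begin{equation}\label{eq:m}
 b\le m,\qquad\Ex\le m,\qquad0<m\le m_0,
\end{equation}
where $m_0$ is a sufficiently small constant. We set $\alpha=\frac{99}{100}$ and $\ell_0=m^{3/5}$. These values, like the exponent $100$, are chosen for convenience. By Lemma~\ref{lem:mult}, $\|w\|_{H^1(\Omega)}\lesssim1+\Ds$.

We first show that almost all of the weak solution lies in a thin neighborhood of $\Gamma$. Let $\bar E_p$ be the closure of the phase $p$ of $\bar\chi$.

\begin{lemma}\label{lem:conf}
There is a constant $K_0$ such that, with $R=K_0m^{3/4}$ and
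\[
 \ZZ=\bigcup_p\{x:\chi_p(x)=1,\ \dist(x,\bar E_p)>R\},
\]
we have $|\ZZ|\lesssim\Ex^2$ and $\mu_{pq}(\{d_{pq}>R\})\lesssim\Ex$ for all $p\ne q$.
\end{lemma}
\begin{proof}
Fix $p$. For small $\lambda>0$, let $\Sigma_\lambda$ consist of the parallels at distance $\lambda$ to the curves of $\partial\bar E_p$, on the outer side. At each junction, the two curves are prolonged until their parallels meet. Let $U_\lambda$ be the open set beyond $\Sigma_\lambda$. It is disjoint from $\bar E_p$ and contains $\{\dist(\cdot,\bar E_p)>C\lambda\}$. Put $R_0=Km^{3/4}$ with $K\ge1$, and let $\mathcal N$ be the union of the $\Sigma_\lambda$ with $R_0/2<\lambda<R_0$.

Apply \eqref{eq:mass} with a function $\psi$ that equals $1$ on $\mathcal N$, is supported in $\{cR_0<\dist(\cdot,\bar E_p)<CR_0\}$, and has gradient $O(1/R_0)$. On its support $d\gtrsim R_0$, except within distance $CR_0$ of a junction. Therefore
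\[
 \mu(\mathcal N)\lesssim m+R_0+b^2/R_0^2\lesssim m^{1/2},\qquad\int_{\mathcal N}\sqrt e\dd\mu\lesssim m^{3/4},
\]
with constants independent of $K$ if $m_0$ is small in terms of $K$.

Consider the parallels to one curve $\Gamma_i$. Over the middle third of $\Gamma_i$, or over all of it if it is closed, \eqref{eq:coerc} gives $|\tau\cdot\nu|\lesssim\sqrt{e_{qp}}$ for every $q$. Over an end third, orient $\tau$ away from the junction. Then $(\tau\cdot\nu)_-\lesssim\sqrt{e_{qp}}$ for every $q$. Indeed, the only new case is that of the second curve of $\partial\bar E_p$ close to the junction. Its inner normal has a positive product with $\tau$, since the angle is less than $\pi$.

By slicing of $BV$ functions \cite[Section~3.11]{AFP}, the following holds for all $\lambda\in(R_0/2,R_0)$ outside a set of measure $Cm^{3/4}$. On each parallel, $\chi_p$ is constant over the middle third and does not increase from there towards the ends. The set of $\lambda$ for which one of these constants is $1$ has measure $O(b^2/R_0)$. We fix $K$ large and obtain a $\lambda$ such that $\mu(\Sigma_\lambda)=0$ and $\chi_p$ has zero trace on $\Sigma_\lambda$.

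Let $U=U_\lambda$ and $F=U\cap\{\chi_p=1\}$, so that $D\mathbf 1_F$ is the restriction of $D\chi_p$ to $U$. Choose a compactly supported Lipschitz field $\zeta$ whose inner normal component on $\partial\bar E_p$ is at least $1$. By \eqref{eq:coerc}, $\zeta\cdot\nu+Ce_{qp}\ge\frac12$ everywhere, and so
\[
 \mu_p(U)\lesssim\Ex+\Bigl|\int_F\dv\zeta\Bigr|\lesssim\Ex+|F|.
\]
We have $|F|\le\|\rho\|_{L^1}\lesssim m$, and $|F|\lesssim\mu_p(U)^2$ by the isoperimetric inequality. Hence $|F|\lesssim\sqrt m\,\mu_p(U)$ can be absorbed, which gives $\mu_p(U)\lesssim\Ex$ and $|F|\lesssim\Ex^2$. Finally, a point within distance $CR_0$ of both $\bar E_p$ and $\bar E_q$ is within distance $C'R_0$ of $\Gamma_{pq}$.
\end{proof}

Note that $R\ll\ell_0$. Outside $\ZZ$, the function $\rho$ vanishes where $d>R$. At distance more than $\ell_0$ from the junctions, the strips $\{|y|<2R\}$ around the curves are disjoint. There, outside $\ZZ$, only the phases $p_i^\pm$ occur in the strip around $\Gamma_i$.

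Fix a smooth $\vartheta:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. On $\Gamma_i$ define the \emph{height}
\[
 h(s)=-\int\vartheta(y/R)\,\rho_{p_i^+}(s,y)\dd y
\]
if $s$ is farther than $2\ell_0$ from the ends, and $h(s)=0$ otherwise. Then $|h|\lesssim R$ and $\|h\|_{L^2}\lesssim m$. We use the norm $\|\phi\|_*=\|\phi\|_{H^1(\Omega)}+\|\phi\|_{L^\infty(\R^2\setminus\Omega)}$. Since $S\beta$ is harmonic off $\Gamma$ and vanishes at infinity, $\|S\beta\|_*\lesssim\|\nabla S\beta\|_{L^2}$.

\begin{lemma}\label{lem:height}
The height satisfies
\begin{gather}
 \Bigl|\int\rho\cdot\phi+\int_\Gamma h[\phi]\Bigr|\lesssim m^{4/3}\|\phi\|_*\qquad\text{for all }\phi,\label{eq:h1}\\
 \|\rho\|_{L^1}\lesssim\|h\|_{L^2}+m^{4/3},\qquad b\lesssim\|h\|_{L^2}+\Ex+m^{21/20}.\label{eq:h2}
\end{gather}
Moreover, there is a function $h^\sharp$ with zero flux, vanishing near the junctions, such that \eqref{eq:h1} holds for $h^\sharp$ and
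\begin{equation}\label{eq:h3}
 \|h^\sharp\|_{H^1}\lesssim m^{9/20},\qquad\|h-h^\sharp\|_{L^2}\lesssim m^{21/20}.
\end{equation}
\end{lemma}
\begin{proof}
The set $\ZZ\cup\{d\le2R,\ r\le3\ell_0\}$ has area $O(m^{27/20})$. By H\"older's inequality and $H^1(\Omega)\subset L^{100}(\Omega)$, it contributes $O(m^{27\alpha/20}\|\phi\|_*)$ to $\int\rho\cdot\phi$, and $27\alpha/20>4/3$. In the remaining part of the strips, $\rho\cdot\phi=\rho_{p_i^+}[\phi]$. Replacing $J[\phi](s,y)$ by $[\phi](s,0)$ costs at most
\[
 C\int\Bigl(\int_{|y|<2R}|\rho|\dd y\Bigr)\bigl(R^{1/2}\|\partial_y\phi(s,\cdot)\|_{L^2}+R|\phi(s,0)|\bigr)\dd s\lesssim bR^{1/2}\|\phi\|_*\lesssim m^{11/8}\|\phi\|_* .
\]
This proves \eqref{eq:h1}.

Write $p=p_i^+$ and work in the part of the strip used to define $h$. There, the measures $\mu_{qp}$ with $q\ne p_i^-$ have mass $O(m)$ by Lemma~\ref{lem:conf}, and $|\nu-n|^2\lesssim e$ for $q=p_i^-$. Thus the negative part of $n\cdot D\chi_p$ has mass $O(m)$. It follows that $\chi_p(s,\cdot)$ is non-decreasing, except for $s$ in a set of measure $O(m)$. On a non-decreasing slice, $\rho_p$ is, up to sign, the characteristic function of an interval with one end at $0$. Hence $\int_{|y|<R}|\rho_p|\dd y\le|h|$ and $\int_{|y|<R}|y||\rho_p|\dd y\le h^2$. Altogether,
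\[
 \|\rho\|_{L^1}\lesssim\|h\|_{L^2}+(m+\ell_0)R+\Ex^2,\qquad b^2\lesssim\|h\|_{L^2}^2+(m+\ell_0)R^2+\Ex^2,
\]
which gives \eqref{eq:h2}.

Let $\psi(s)$ be a test function supported farther than $2\ell_0$ from the ends. Integrating $\chi_p$ against the divergence of $\psi^2\vartheta(y/R)n$ gives $\int\psi^2\vartheta\dd\mu_p\lesssim\|\psi\|_{L^2}^2+m\|\psi\|_\infty^2$. Doing the same with $\psi\vartheta(y/R)\tau$ gives
\[
 \Bigl|\int h\psi'\Bigr|=\Bigl|\int\psi\vartheta\,\tau\cdot\nu\dd\mu_p\Bigr|\lesssim\sqrt m\,\|\psi\|_{L^2}+m\|\psi\|_\infty .
\]
The two jumps of $h$ at the cut-off points are $O(R)$. By duality, every kernel $K$ therefore satisfies $\|K*h'\|_{L^2}\lesssim\sqrt m\|K\|_{L^1}+R\|K\|_{L^2}$.

Let $K_0'{}$ be an even mollifier supported in $[-\ell_0,\ell_0]$, which we denote from now on by $\varphi$. Write $\delta_0-\varphi=K_1'=K_2''$, where $K_j$ is supported in the same interval and $|K_j|\lesssim\ell_0^{j-1}$. Then $\|\varphi*h'\|_{L^2}\lesssim m^{9/20}$ and $\|K_j*h'\|_{L^2}\lesssim\ell_0^jm^{9/20}$. Since $h-\varphi*h=K_1*h'=(K_2*h')'$, this difference is $O(m^{21/20})$ in $L^2$ and, by interpolation, $O(m^{27/20})$ in $H^{-1/2}$. By the trace theorem, \eqref{eq:h1} holds for $\varphi*h$.

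Taking $\phi$ constant shows that the flux of $\varphi*h$ is $O(m^{4/3})$. The adjacency graph of the phases is connected, so this flux can be removed by adding $O(m^{4/3})$ multiples of fixed bump functions on the curves. The result is $h^\sharp$.
\end{proof}

We turn to the test fields. A function $\beta$ with zero flux and $\beta\in W^{2,100}(\Gamma_i)$ for all $i$ is \emph{admissible} if at each junction there is $P_\beta\in\R^2$ with
\begin{align}
 \beta_i&=P_\beta\cdot n_i\quad\text{for the three curves},\label{eq:J1}\\
 \sum_i\varepsilon_ia_i&(\beta_i'+\varkappa_iP_\beta\cdot\tau_i)\,\tau_i=0.\label{eq:J2}
\end{align}
Equation \eqref{eq:J2} is the linearized junction condition. For $0<\ell\le r_0$ put
\[
 \|\beta\|_{(\ell)}=\ell^{-1/2}\|\beta\|_{L^2}+\ell^{1+\alpha}\|\beta''\|_{L^{100}},\qquad L\beta=-(a\beta')'.
\]
By the rescaled Sobolev inequality, this norm controls $\|\beta\|_\infty+\ell\|\beta'\|_\infty+\ell^{1+\alpha}|\beta'|_{C^\alpha}$ on each curve.

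\begin{lemma}\label{lem:ext}
If $\beta$ is admissible and $\|\beta\|_{(\ell)}\le1$, there is $B\in C_c^{1,\alpha}(\Omega;\R^2)$ with $B\cdot n=\beta$ and $\dv B=0$ on $\Gamma$, and
\[
 \|B\|_\infty+\ell\|\nabla B\|_\infty+\ell^{1+\alpha}|\nabla B|_{C^\alpha}\lesssim1,\qquad\|B\|_{L^4(\Gamma)}\lesssim\ell^{1/4}.
\]
\end{lemma}
\begin{proof}
The map $M\mapsto(\tau\mapsto\tau^\perp\cdot M\tau)$ identifies trace-free matrices with binary quadratic forms. The three tangents at a junction are pairwise independent. Hence there is a trace-free $M=O(\ell^{-1})$ with $n_i\cdot M\tau_i=\beta_i'+\varkappa_iP_\beta\cdot\tau_i$ for the three curves.

On $\Gamma_i$ set $B=\beta n+\beta^\top\tau$. Here $\beta^\top$ is a smooth profile of scale $\ell$, supported within distance $\ell$ of the ends, and chosen so that $B=P_\beta$ and $\partial_sB=M\tau$ at each end. Prescribe $\partial_nB=-(\tau\cdot\partial_sB)n+\beta^\bot\tau$, where $\beta^\bot$ is affine and equals $\tau\cdot Mn$ at the ends. On closed curves take $\beta^\top=\beta^\bot=0$.

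These are divergence-free $C^{1,\alpha}$ jets on the curves, and they agree at the junctions. As the angles are positive, they form a $C^{1,\alpha}$ jet on $\Gamma$. Whitney's theorem \cite[Chapter~VI, Theorem~4]{St70} extends a bounded $C^{1,\alpha}$ jet from any closed set, with a constant independent of the set. Apply it to $\Gamma/\ell$ and cut off at distance $1$. The last bound follows from $\|\beta\|_{L^4}^2\le\|\beta\|_{L^2}\|\beta\|_\infty$ and the support of $\beta^\top$.
\end{proof}

The next estimate says that $[v]=-Lh$ holds weakly, up to an error that is linear in $m$ when $\Ds$ is counted as $\sqrt m$.

\begin{proposition}\label{prop:lin}
If $\ell_0\le\ell\le r_0$ and $\beta$ is admissible, then
\[
 \Bigl|\int\nabla v:\nabla S\beta+\int_\Gamma h\,L\beta\Bigr|\lesssim\bigl(m\,\ell^{-1.44}+\Ds\sqrt m\,\ell^{1/4}\bigr)\|\beta\|_{(\ell)} .
\]
\end{proposition}
\begin{proof}
Let $\|\beta\|_{(\ell)}=1$, take $B$ from Lemma~\ref{lem:ext}, and put $N_1=\ell^{-1}$ and $N_2=\ell^{-1-\alpha}$. We write $\simeq$ for equality up to $O(mN_1+m^{4/3}N_2)$. Since $m\le\ell^{5/3}$, this error is $O(m\ell^{-1.44})$.

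\emph{Step 1.} Subtracting \eqref{eq:GT} for the two solutions gives
\begin{equation}\label{eq:sub}
 \int\nabla v:\nabla S\beta=\int_\Gamma[v]\beta=-(\delta\mu-\delta\bar\mu)(B)+\int\rho\cdot\bigl(w\dv B+\nabla\bar w\,B+\nabla v\,B\bigr).
\end{equation}
Since $|\dv B|\lesssim N_2d^\alpha$, H\"older's inequality bounds the term with $w$ by
\[
 CN_2\|w\|_{L^{100}(\Omega)}\,b^{2\alpha}\lesssim N_2(1+\Ds)\,m^{1.98},
\]
and $N_2m^{1.98}\le\sqrt m\,\ell^{1/4}$. The term with $\bar w$ is $O(m)$ by \eqref{eq:slice}. For the last term we use $|B|\le|B\circ\pi|+CRN_1$ on $\{d\le R\}$ and obtain
\[
 \int|\rho|^2|B|^2\lesssim b\|B\|_{L^4(\Gamma)}^2+mR^2N_1^2+|\ZZ|\lesssim m\,\ell^{1/2}.
\]
So the last integral in \eqref{eq:sub} obeys the asserted bound. It remains to show that $(\delta\mu-\delta\bar\mu)(B)\simeq\int_\Gamma hL\beta$.

\emph{Step 2.} Let $\tau_{pq}=n_{pq}^\perp$ and $a_{pq}=\tau_{pq}\cdot D^2\gamma_{pq}(n_{pq})\tau_{pq}$. Taylor's formula and \eqref{eq:coerc} give
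\[
 D\gamma_{pq}(\nu)=\xi_q-\xi_p+a_{pq}(\nu\cdot\tau_{pq})\tau_{pq}+O(e_{pq}).
\]
By \eqref{eq:compat}, the part of $\delta\mu(B)$ coming from $\xi_q-\xi_p$ equals $\sum_p\int\chi_p\dv\bigl((\nabla B^\top\xi_p^\perp)^\perp\bigr)$. The second derivatives of $B$ cancel in this divergence, so the formula extends from smooth $B$ to $B\in C^1$, and the divergence is $O(N_1)$. The same expression with $\bar\chi$ is exactly $\delta\bar\mu(B)$. As $\|\rho\|_{L^1}\lesssim m$, we conclude that
\[
 (\delta\mu-\delta\bar\mu)(B)\simeq I:=-\int Q_{pq}\,(\nu\cdot\tau_{pq})\dd\mu,\qquad Q_{pq}(x)=a_{pq}\,n_{pq}\cdot\nabla B(x)\tau_{pq}.
\]
On $\Gamma_i$ this coefficient is $Q_i=a(\beta'+\varkappa B\cdot\tau)$. It satisfies
\begin{equation}\label{eq:Q}
 |Q_i|\lesssim N_1,\qquad\|Q_i'\|_{L^{100}}\lesssim N_2,\qquad\|Q_i'+L\beta\|_{L^{100}}\lesssim N_1 .
\end{equation}

\emph{Step 3.} We replace $I$ by a flux. By \eqref{eq:J2}, at each junction there are constant vectors $\eta_p^k=O(N_1)$ with $[\eta^k]_i=(Q_i\tau_i)(\TJ_k)$. Let $\omega_k=\vartheta(|x-\TJ_k|/\ell_0)$ and $\omega=\sum_k\omega_k$, and define
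\[
 \eta_p=\sum_k\omega_k\eta_p^k+(1-\omega)\sum_{i:\,p_i^+=p}\vartheta(y/R)\,Q_i(s)\tau_i(s).
\]
We compare $(\eta_q-\eta_p)\cdot\nu$ with $Q_{pq}(\nu\cdot\tau_{pq})$ in three regions.
\begin{itemize}
\item On $\{d_{pq}>R\}$, both are $O(N_1)$, and the mass is $O(m)$.
\item On $\{d_{pq}\le R,\ \omega=0\}$, they differ by $O(N_2d_{pq}^\alpha\sqrt e)$. As $d_{pq}^{2\alpha}\lesssim R^{2\alpha-1}e$, the integral of this difference is $O(N_2R^{\alpha-1/2}m)$.
\item On $\{d_{pq}\le R,\ \omega>0\}$, they differ by $O(N_2\ell_0^\alpha\sqrt e+N_1\ell_0)$. The mass is $O(\ell_0)$ by \eqref{eq:mass}, so the integral is $O(N_2\ell_0^{\alpha+1/2}\sqrt m+N_1\ell_0^2)$.
\end{itemize}
The powers of $m$ that multiply $N_2$ are $1.3675$ and $1.394$, so all three errors are $\simeq0$. By \eqref{eq:compat}, $I\simeq\int\chi\cdot\dv\eta$. Furthermore, $\int\bar\chi\cdot\dv\eta=-\int_\Gamma[\eta]\cdot n=O(N_1\ell_0^2)$. Hence $I\simeq\int\rho\cdot\dv\eta$.

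\emph{Step 4.} We have $|\dv\eta|\lesssim N_1/\ell_0$, plus $C|Q_i'(s)|$ in the strips. So $\ZZ$ contributes $O(m^2N_1/\ell_0+m^{2\alpha}N_2)\simeq0$. Where $\omega=1$, the divergence vanishes. In the rest of the strip around $\Gamma_i$, outside $\ZZ$,
\[
 \rho\cdot\dv\eta=\rho_{p_i^+}\Bigl((1-\omega)\vartheta J^{-1}Q_i'+\sum_k\nabla\omega_k\cdot\bigl((Q_i\tau_i)(\TJ_k)-(Q_i\tau_i)(s)\bigr)\Bigr).
\]
By \eqref{eq:Q}, the sum is $O(N_2\ell_0^{\alpha-1}+N_1)$ on a set of area $O(\ell_0R)$. The part of the first term with $r\le3\ell_0$ contributes $O(R\ell_0^\alpha N_2)$. Since $R\ell_0^\alpha\lesssim m^{1.344}$, both are $\simeq0$. What remains is $-\int_\Gamma hQ_i'$. By \eqref{eq:Q} and $\|h\|_{L^2}\lesssim m$, it is $\simeq\int_\Gamma hL\beta$.
\end{proof}

\section{Dual problem and uniqueness}\label{sec:dual}

Fix a time $t_*$ and consider the network $\Gamma(t_*)$. Let $\mathbb V$ be the space of $\beta\in\prod_iH^1(\Gamma_i)$ that have zero flux and satisfy \eqref{eq:J1}. Define
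\begin{align*}
 (\beta,\psi)_0&=\int\nabla S\beta:\nabla S\psi=\int_\Gamma[S\beta]\psi,\\
 \mathfrak a(\beta,\psi)&=\int_\Gamma(a\beta'\psi'+C_0\beta\psi)+\sum_k\sum_i\varepsilon_ia_i\varkappa_i\,(P_\beta\cdot\tau_i)(P_\psi\cdot n_i),
\end{align*}
where the double sum is evaluated at the junctions. Forms of this kind are familiar from the linear stability theory of triple junctions \cite{GIK10}.

The antisymmetric part of a junction term is a multiple of $\sum_i\varepsilon_ia_i\varkappa_i=\sum_i\varepsilon_i[\bar w]_i=0$. Hence $\mathfrak a$ is symmetric. For a large constant $C_0$ it is equivalent to the $H^1$ inner product. Let $\mathbb H$ be the completion of $\mathbb V$ for $(\cdot,\cdot)_0$. Since $(\beta,\beta)_0\lesssim\|\beta\|_{L^2}^2$, the embedding $\mathbb V\subset\mathbb H$ is compact. Thus $\mathfrak a$ defines a self-adjoint operator $A\ge c$ on $\mathbb H$. We write $|\beta|_j^2=(A^{j/2}\beta,A^{j/2}\beta)_0$, so that $|\cdot|_1$ is equivalent to the $H^1$ norm.

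\begin{lemma}\label{lem:op}
For $\beta\in\mathbb V$ and $0<\ell\le r_0$,
\begin{equation}\label{eq:interp}
 \|\beta\|_{L^2}\lesssim\ell^{-1/2}|\beta|_0+\ell\,|\beta|_1 .
\end{equation}
If also $A\beta\in\mathbb V$, then $\beta$ is admissible, and there is $c_\beta\in\R^{I_P}$ with
\begin{equation}\label{eq:ell}
 L\beta+C_0\beta=[SA\beta+c_\beta],\qquad|c_\beta|+\|\beta''\|_{L^{100}}\lesssim|\beta|_2 .
\end{equation}
\end{lemma}
\begin{proof}
Let $\theta(s)$ be a cut-off that vanishes within distance $\ell$ of the ends and equals $1$ beyond distance $2\ell$. Near $\Gamma_i$ let $\phi_{p_i^+}=\theta\beta\,\vartheta(y/(c\ell))$, and let the other components vanish. For small $c$ the supports are disjoint and $[\phi]=\theta\beta$. Hence
\[
 \int_\Gamma\theta\beta^2=\int\nabla S\beta:\nabla\phi\lesssim|\beta|_0\bigl(\ell^{-1/2}\|\beta\|_{L^2}+\ell^{1/2}|\beta|_1\bigr).
\]
Also $\int_\Gamma(1-\theta)\beta^2\lesssim\ell\|\beta\|_\infty^2\lesssim\ell\|\beta\|_{L^2}|\beta|_1$. Young's inequality gives \eqref{eq:interp}.

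Consider $\psi\mapsto\mathfrak a(\beta,\psi)-\int_\Gamma[SA\beta]\psi$ on the $H^1$ functions satisfying \eqref{eq:J1}. It vanishes when $\psi$ has zero flux, so it equals $\int_\Gamma[c_\beta]\psi$ for some $c_\beta$ with zero sum. Testing with bump functions bounds $c_\beta$. This gives the equation in \eqref{eq:ell}, whose natural boundary condition is \eqref{eq:J2}. The estimate for $\beta''$ follows from the equation and from the trace inequality $\|SA\beta\|_{L^{100}(\Gamma)}\lesssim|A\beta|_0$.
\end{proof}

\begin{proposition}\label{prop:dual}
There are constants $T_*,m_0>0$ with the following property. Let $T'\le T_*$. Suppose that \eqref{eq:m} holds for a.e.\ $t\in(0,T')$ and that $\int_0^{T'}\Ds^2\le m$. Then for a.e.\ $t_*\in(0,T')$,
\[
 \|h(t_*)\|_{L^2}\lesssim m\bigl(T_*^{1/60}+m^{0.03}\bigr)+b(0)/m .
\]
The implied constant does not change if $T_*$ and $m_0$ are decreased.
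\end{proposition}
\begin{proof}
\emph{Step 1: the dual solution.} We use the operator $A$ of the time $t_*$. By \eqref{eq:interp} with $\ell=\sigma^{1/3}$, the map $e^{-\sigma A}:\mathbb H\to L^2(\Gamma)$ has norm $O(\sigma^{-1/6})$ for small $\sigma$. Given $\psi$ with $\|\psi\|_{L^2}\le1$, define $\beta^\sigma\in\mathbb H$ by
\[
 (\beta^\sigma,z)_0=\int_\Gamma\psi\,e^{-\sigma A}z\qquad\text{for all }z\in\mathbb H .
\]
Then $\beta^{\sigma+\sigma'}=e^{-\sigma'A}\beta^\sigma$, and so $|\beta^\sigma|_j\lesssim\sigma^{-1/6-j/2}$ for $0\le j\le4$. For $0\le t\le t_*$ set
\[
 \ell=\ell(t)=(t_*-t+\ell_0^3)^{1/3},\qquad\beta(t)=\beta^{\ell^3},\qquad Y=\ell^{-1.51}.
\]
We have $\ell_0\le\ell\le r_0$ if $T_*$ and $m_0$ are small. Moreover, $\partial_t\beta=A\beta$, and Lemma~\ref{lem:op} gives
\begin{equation}\label{eq:beta}
 |\beta|_2\lesssim\ell^{-7/2},\qquad\|A\beta\|_{L^2}\lesssim\ell^{-4},\qquad\|\beta\|_{(\ell)}+\ell^3\|A\beta\|_{(\ell)}\lesssim Y .
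\end{equation}

\emph{Step 2: transport to $\Gamma(t)$.} Regard $\beta(t)$ as a function of the parameter $u$, and hence as a function on $\Gamma(t)$. Admissibility at time $t$ is a finite linear system $\mathcal C_t\beta=0$ for the end values, the end derivatives and the fluxes. Its coefficients are Lipschitz in $t$. It is onto on a fixed finite-dimensional space of smooth functions: end values adjust \eqref{eq:J1}, end derivatives adjust \eqref{eq:J2}, and interior bumps adjust the fluxes. Let $\mathcal C_t^+$ be a Lipschitz right inverse with values in that space, and put
\[
 z=-\mathcal C_t^+(\mathcal C_t-\mathcal C_{t_*})\beta,\qquad\tilde\beta=\beta+z .
\]
Then $\tilde\beta(t)$ is admissible at time $t$, and $z(t_*)=0$. Since $t_*-t\le\ell^3$, \eqref{eq:beta} gives $|z|\lesssim\ell^2Y$, $|\partial_tz|\lesssim Y/\ell$ and $\|\tilde\beta\|_{(\ell)}\lesssim Y$. Define
\[
 \phi(t)=\mathcal S_t\bigl(\tilde\beta\,|\partial_uX(t)|\bigr),\qquad g(t)=\mathcal S_t\bigl(A\beta\,|\partial_uX(t_*)|\bigr)+c_\beta .
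\]
By \eqref{eq:chain} and \eqref{eq:beta},
\begin{equation}\label{eq:phit}
 \partial_t\phi=g-c_\beta+O(\Lambda Y/\ell).
\end{equation}

The velocity $\partial_tX$ is a Lipschitz function on $\Gamma(t)$. Therefore the kernel $G(X_i(t,u)-X_j(t,u'))$ differs from its value at time $t_*$ by $O(\ell^3)$, uniformly in $u$ and $u'$. The coefficients of $L$, written in the variable $u$, also change by $O(\ell^3)$. With \eqref{eq:ell} and \eqref{eq:beta}, it follows that at time $t$
\begin{equation}\label{eq:g}
\begin{aligned}
 \|g\|_*^2&\lesssim|\beta|_2^2+\ell^3\|A\beta\|_{L^1}^2\lesssim\ell^{-7},\\
 \|[g]-L\tilde\beta\|_{L^2}&\lesssim\ell^3\|A\beta\|_{L^1}+\ell^3\|\beta\|_{H^2}+\|\beta\|_{L^2}+|z|\lesssim Y/\ell .
\end{aligned}
\end{equation}

\emph{Step 3: duality.} We combine \eqref{eq:phit}, $\int\rho=0$, \eqref{eq:slice}, \eqref{eq:h1} and \eqref{eq:g} to obtain
\[
 \int\rho\cdot\partial_t\phi=-\int_\Gamma hL\tilde\beta+O\bigl(mY/\ell+m^{4/3}\ell^{-7/2}\bigr).
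\]
By Proposition~\ref{prop:lin}, the main term cancels against $-\int\nabla v:\nabla\phi$ in \eqref{eq:chain}. Using $m\le\ell^{5/3}$ once more, we arrive at
\[
 \Bigl|\frac{\mathrm d}{\mathrm dt}\int\rho\cdot\phi\Bigr|\lesssim m\,\ell^{-2.95}+\Ds\sqrt m\,\ell^{-1.26}.
\]
Since $\ell^3=t_*-t+\ell_0^3$, the first power of $\ell$ is integrable in time and the second is square integrable, uniformly in $\ell_0$. Also $\|\phi(0)\|_\infty\lesssim\ell_0^{-1.51}\le1/m$. Hence
\[
 \Bigl|\int\rho(t_*)\cdot\phi(t_*)\Bigr|\lesssim m\,(t_*+\ell_0^3)^{1/60}+b(0)/m .
\]

\emph{Step 4: the final time.} Put $\sigma_0=\ell_0^3$, so that $\phi(t_*)=S\beta^{\sigma_0}$ and $\|\phi(t_*)\|_*\lesssim\ell_0^{-1/2}$. The function $h^\sharp$ of Lemma~\ref{lem:height} belongs to $\mathbb V$, and
\[
 \int\rho(t_*)\cdot\phi(t_*)=-(\beta^{\sigma_0},h^\sharp)_0+O(m^{4/3}\ell_0^{-1/2})=-\int_\Gamma\psi\,e^{-\sigma_0A}h^\sharp+O(m^{31/30}).
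\]
As $\psi$ was arbitrary, this bounds $\|e^{-\sigma_0A}h^\sharp\|_{L^2}$. Finally, $|(1-e^{-\sigma_0A})h^\sharp|_0\le\sigma_0^{1/2}|h^\sharp|_1$. So \eqref{eq:interp} and \eqref{eq:h3} give
\[
 \|(1-e^{-\sigma_0A})h^\sharp\|_{L^2}+\|h-h^\sharp\|_{L^2}\lesssim\ell_0m^{9/20}+m^{21/20}\lesssim m^{21/20}.
\]
Since $\ell_0^{1/20}=m^{0.03}$, the assertion follows.
\end{proof}

We can now prove the main result.

\begin{theorem}[Weak--strong uniqueness and stability]\label{thm:main}
Let $(\bar\chi,\bar w)$ be a strictly calibrated classical solution on $[0,T]$. Every weak solution with $\chi^0=\bar\chi(0)$ satisfies $\chi(t)=\bar\chi(t)$ for all $t\in[0,T]$, and $\mu_t=\bar\mu_t$ and $w(t)=\bar w(t)$ for a.e.\ $t$.

More generally, there are $C,\theta,D_0>0$ with the following property. If $\chi^0$ has the same phase areas as $\bar\chi(0)$ and
\[
 D:=\|\chi^0-\bar\chi(0)\|_{L^1}+\bigl(E(\chi^0)-E(\bar\chi(0))\bigr)_+\le D_0,
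\]
then every weak solution starting from $\chi^0$ satisfies
\[
 \sup_{0\le t\le T}\|\chi(t)-\bar\chi(t)\|_{L^1}+\int_0^T\|\nabla(w-\bar w)\|_{L^2}^2\dd t\le CD^\theta .
\]
\end{theorem}
\begin{proof}
Let $\Theta_0=\Theta(0)_+$ and $m=m(T')=C_1(\sup_{[0,T']}b+\Theta_0)$. By Proposition~\ref{prop:rel} and \eqref{eq:slice}, the constant $C_1\ge1$ can be chosen so that $\Ex$, $\Theta$ and $\int_0^t\Ds^2$ are at most $m$ on $(0,T')$.

Suppose that $T'\le T_*$ and $0<m\le m_0$, and write
\[
 \mathcal R=m\bigl(T_*^{1/60}+m_0^{0.03}\bigr)+b(0)/m+\Theta_0 .
\]
At a.e.\ time in $(0,T')$, Proposition~\ref{prop:dual} gives $\|h\|_{L^2}\lesssim\mathcal R$. The first part of \eqref{eq:h2} gives $\|\rho\|_{L^1}\lesssim\mathcal R$. Then Proposition~\ref{prop:rel} gives $\Ex\lesssim\mathcal R$, and the second part of \eqref{eq:h2} gives $b\lesssim\mathcal R$. Hence $m\lesssim\mathcal R$. After decreasing $T_*$ and $m_0$, we absorb the first term of $\mathcal R$ and find
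\begin{equation}\label{eq:step}
 m(T')\le C\bigl(\Theta_0+b(0)^{1/2}\bigr).
\end{equation}
This is trivially true if $m=0$. The function $m(T')$ is continuous. So if $\Theta_0+b(0)$ is small, it never reaches $m_0$, and \eqref{eq:step} holds up to $T'=\min(T_*,T)$.

We have used \eqref{eq:EI} only with some fixed number on its right-hand side. The argument can therefore be restarted at time $T_*$, with $b(T_*)$ and $\Theta(T_*)$ as data, and both are at most $m(T_*)$. Finitely many steps give the stability estimate, because $b^2\le\|\rho\|_{L^1}\lesssim b$.

If $D=0$, then $b$, $\Ex$ and $\Ds$ vanish. By \eqref{eq:coerc}, $\mu_{pq}$ is then concentrated on $\{x\in\Gamma_{pq},\ \nu=n_{pq}(x)\}$, and \eqref{eq:compat} forces $\mu=\bar\mu$. Finally, $v$ is constant in space, and it vanishes by \eqref{eq:GT} and Lemma~\ref{lem:mult}.
\end{proof}

\begin{corollary}\label{cor:piece}
Let $0=t_0<\dots<t_N=T$. Suppose that $\bar\chi$ is a strictly calibrated classical solution on every compact subinterval of each $[t_{j-1},t_j)$. Suppose also that $\bar\chi-\bar\chi(0)$ is continuous in $L^1$ and that $E(\bar\chi)$ is continuous on $[0,T]$. Then every weak solution starting from $\bar\chi(0)$ satisfies $\chi=\bar\chi$ on $[0,T]$.
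\end{corollary}
\begin{proof}
By Theorem~\ref{thm:main} and continuity, $\chi=\bar\chi$ on $[0,t_1]$ and $E(\chi^0)-\int_0^{t_1}\|\nabla w\|_{L^2}^2=E(\bar\chi(t_1))$. So the restriction to $[t_1,T]$ is a weak solution starting from $\bar\chi(t_1)$, and we conclude by induction.
\end{proof}

\begin{remark}
In the three-circle solution of \cite{EGN24}, which is the benchmark of \cite{E26}, the inner disc vanishes in finite time and leaves two stationary circles. By Corollary~\ref{cor:piece}, this is the only weak solution for all times. Likewise, no weak solution can leave a strictly calibrated stationary network, such as the standard double bubble.
\end{remark}

\section{Polygonal scheme}\label{sec:scheme}

The implicit scheme of \cite{LS95,BGS98} directly yields only half of the dissipation in \eqref{eq:EI}. We recover all of it by under-relaxation. This amounts to explicit gradient descent for the Moreau envelope of the energy, a standard device in optimization. No calibration hypothesis is needed in this section, except in the last assertion of Theorem~\ref{thm:scheme}.

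A partition is \emph{polygonal} if its interface consists of finitely many segments. For bounded, compactly supported $f$ with zero mean, put $\|f\|_{-1}=\|\nabla G*f\|_{L^2}$. If $f$ is also $BV$, then
\[
 \|f\|_{-1}^2=-\frac1{8\pi}\iint|x-x'|^2\bigl(1-\log|x-x'|\bigr)\dd Df(x):\mathrm dDf(x').
\]
Thus the functional below involves only integrals over segments.

Fix parameters $0<\Delta t\le\lambda\le1$ and $0<\mathrm{tol}\le\lambda$, and a polygonal partition $\chi^{\rm in}$. Let $\mathcal P$ be the set of polygonal partitions, of any topology, with the same phase areas as $\chi^{\rm in}$. Define
\[
 \mathcal J(\chi,f)=E(\chi)+\frac1{2\lambda}\|\chi-f\|_{-1}^2 .
\]
Start from $f^{(0)}=\chi^{(-1)}=\chi^{\rm in}$. For $n\ge0$, choose $\chi^{(n)}\in\mathcal P$ with
\begin{equation}\label{eq:scheme}
 \mathcal J_n:=\mathcal J(\chi^{(n)},f^{(n)})\le\min\Bigl\{\mathcal J(\chi^{(n-1)},f^{(n)}),\ \inf_{\mathcal P}\mathcal J(\cdot,f^{(n)})+\mathrm{tol}\Bigr\},
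\end{equation}
which is always possible, and set
\[
 W^{(n)}=\frac1\lambda G*(f^{(n)}-\chi^{(n)}),\qquad f^{(n+1)}=f^{(n)}+\frac{\Delta t}\lambda(\chi^{(n)}-f^{(n)})=f^{(n)}+\Delta t\,\Delta W^{(n)} .
\]
The areas are conserved exactly.

\begin{proposition}\label{prop:diss}
We have $\mathcal J_0\le E(\chi^{\rm in})$ and $\mathcal J_{n+1}+\bigl(1-\frac{\Delta t}{2\lambda}\bigr)\Delta t\,\|\nabla W^{(n)}\|_{L^2}^2\le\mathcal J_n$.
\end{proposition}
\begin{proof}
The first claim follows from \eqref{eq:scheme}. For the second, note that $\mathcal J_n=E(\chi^{(n)})+\frac\lambda2\|\nabla W^{(n)}\|_{L^2}^2$, while
\[
 \mathcal J_{n+1}\le\mathcal J(\chi^{(n)},f^{(n+1)})=E(\chi^{(n)})+\tfrac\lambda2\bigl(1-\tfrac{\Delta t}\lambda\bigr)^2\|\nabla W^{(n)}\|_{L^2}^2 .\qedhere
\]
\end{proof}

By the density theorem of Braides, Conti and Garroni \cite{BCG17}, every partition whose phases $p\ge1$ are bounded is an $L^1$-limit of polygonal partitions with converging energies.

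\begin{theorem}[Global existence and convergence]\label{thm:scheme}
Let $\chi^0$ be a partition with bounded phases $p\ge1$, and let $T<\infty$ be arbitrary. Consider a sequence of runs of \eqref{eq:scheme} with
\[
 \chi^{\rm in}\to\chi^0\text{ in }L^1,\qquad E(\chi^{\rm in})\to E(\chi^0),\qquad\lambda\to0,\qquad\frac{\Delta t}\lambda\to0,\qquad\frac{\mathrm{tol}}\lambda\to0 .
\]
Then a subsequence of the piecewise constant interpolants of $\chi^{(n)}$ converges in $L^1$, uniformly on $[0,T]$, to a weak solution starting from $\chi^0$. If $\chi^0=\bar\chi(0)$ with $\bar\chi$ as in Theorem~\ref{thm:main} or Corollary~\ref{cor:piece}, the whole sequence converges to $\bar\chi$.
\end{theorem}
\begin{proof}
Constants may now depend on $\chi^0$, on $T$ and on the test field.

\emph{Step 1: compactness.} Let $\hat\chi$ and $\hat W$ be the piecewise constant interpolants, and $\hat f$ the piecewise linear one. Then $\partial_t\hat f=\Delta\hat W$. By Proposition~\ref{prop:diss}, $E(\hat\chi)$ and $\int\|\nabla\hat W\|_{L^2}^2\dd t$ are bounded, and
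\[
 \|\hat\chi-\hat f\|_{-1}\lesssim\lambda^{1/2},\qquad\|\hat f(t)-\hat f(t')\|_{-1}\lesssim|t-t'|^{1/2}.
\]
For $p\ge1$ and $\psi\in C_c^\infty$, area conservation gives
\[
 \int(1-\psi)\hat\chi_p(t)\le\int(1-\psi)\chi_p^{\rm in}+C\|\nabla\psi\|_{L^2}.
\]
Logarithmic cut-offs show that the phases are tight. Together with the perimeter bound, all $\hat\chi(t)$ lie in one $L^1$-compact set of partitions. The Arzel\`a--Ascoli argument gives a subsequence converging uniformly in time to a continuous limit $\chi$.

\emph{Step 2: the Gibbs--Thomson law.} Fix a step and drop the index $n$. Let $\mu$ be the canonical measure of the polygon $\chi$, and take the fields $\zeta^j$ of Lemma~\ref{lem:mult}. Choose the constant vector in $w=W+\text{const}$ so that $\sum_pw_p=0$ and the residual
\[
 \operatorname{Res}(\zeta)=\delta\mu(\zeta)-\int\chi\cdot\dv(w\zeta)
\]
vanishes for every $\zeta^j$. Then $\|w\|_{H^1(\Omega)}\le C_\Omega(1+\|\nabla W\|_{L^2})$ for every disc $\Omega$.

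Given $\zeta\in C_c^2$, subtract a bounded combination of the $\zeta^j$ to obtain $\int\chi_p\dv\zeta=0$ for all $p$. This does not change the residual. By the implicit function theorem, there are $a_j(\sigma)=O(\sigma^2)$, with $a_j'(\sigma)=O(\sigma)$, such that
\[
 \Phi_\sigma=\mathrm{id}+\sigma\zeta+\sum_ja_j(\sigma)\zeta^j
\]
preserves all phase areas. Put $\chi_\sigma=\chi\circ\Phi_\sigma^{-1}$. Replace the fields by piecewise affine interpolants, which converge in $W^{1,\infty}$, and readjust the $a_j$. This approximates $\chi_\sigma$ by elements of $\mathcal P$, with convergence of $\mathcal J$. Hence $\mathcal J(\chi,f)\le\mathcal J(\chi_\sigma,f)+\mathrm{tol}$.

With $U_\sigma=(\partial_\sigma\Phi_\sigma)\circ\Phi_\sigma^{-1}$, which is $\zeta+O(\sigma)$ in $C^1$, we have
\[
 \int(\chi_\sigma-\chi)\cdot\phi=\int_0^\sigma\!\!\int\chi_{\sigma'}\cdot\dv(\phi U_{\sigma'})\dd\sigma' .
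\]
The left-hand side does not change when a constant is added to $\phi$. Therefore $\|\chi_\sigma-\chi\|_{-1}\lesssim|\sigma|$. The perimeter bound gives $\|\chi_\sigma-\chi\|_{L^2}\lesssim|\sigma|^{1/2}$, and so
\begin{align*}
 \mathcal J(\chi_\sigma,f)-\mathcal J(\chi,f)&=E(\chi_\sigma)-E(\chi)-\int(\chi_\sigma-\chi)\cdot W+\frac1{2\lambda}\|\chi_\sigma-\chi\|_{-1}^2\\
 &=\sigma\operatorname{Res}(\zeta)+O\bigl(\sigma^2/\lambda+|\sigma|^{3/2}\|\nabla W\|_{L^2}\bigr).
\end{align*}
Choosing $\sigma=\pm(\lambda\,\mathrm{tol})^{1/2}$ yields $|\operatorname{Res}(\zeta)|\lesssim(\mathrm{tol}/\lambda)^{1/2}+\lambda^{1/2}\|\nabla W\|_{L^2}$. This tends to zero in $L^2(0,T)$.

\emph{Step 3: the limit.} Along a further subsequence, the potentials converge weakly in $L^2(0,T;H^1_{\rm loc})$ to some $w$. The canonical measures, multiplied by $\mathrm dt$, converge vaguely. Their masses are bounded uniformly in time, so the limit has the form $\mu_t\otimes\mathrm dt$. The identities \eqref{eq:compat}, \eqref{eq:GT} and $\partial_t\chi=\Delta w$ pass to the limit, because they are linear in $(\mu,w)$ and $\hat\chi$ converges strongly. Proposition~\ref{prop:diss}, $\Delta t/\lambda\to0$ and lower semicontinuity give \eqref{eq:EI}. The last assertion follows from uniqueness of the limit.
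\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have given one class of weak solutions of the planar anisotropic multi-phase Mullins--Sekerka flow in which both global existence and weak--strong uniqueness hold. Solutions exist for all bounded data of finite perimeter (Theorem~\ref{thm:scheme}). They coincide with any strictly calibrated classical solution (Theorem~\ref{thm:main}), also across singular times of the kind described in Corollary~\ref{cor:piece}. In particular, hidden or diffuse interfaces cannot form while such a classical solution exists.

Several restrictions remain. The argument is planar, and the junction angles must be less than $\pi$. The classical solution is assumed to be given, as in \cite{E26}; we do not prove local existence for networks with moving junctions. Our weak solutions have a single potential, whereas those of \cite{FHLS24} have two but must be integer-rectifiable, so neither class is known to contain the other. Finally, the scheme \eqref{eq:scheme} is not the linear scheme of \cite{E26}. It requires an approximate global minimization at each step, and we give neither a bound on the number of vertices nor a convergence rate.

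\end{document}
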